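\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,esint}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\ical}{\mathcal{I}}
\newcommand{\jcal}{\mathcal{J}}
\newcommand{\ycal}{\mathcal{Y}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}[maintheo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Fluctuations of nodal volumes]{Fluctuations of the nodal volume of Riemannian random waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a central limit theorem for the nodal volume of a Gaussian combination of eigenfunctions with frequencies in $[\lambda-\eta,\lambda]$. It holds on every closed Riemannian manifold, for every $\eta$ between a constant and $\lambda$. We also show that the variance obeys a universal asymptotic law once $\eta\gg\lambda^{1/3}$ (up to a logarithm on surfaces), and that this threshold is optimal.
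\end{abstract}

\maketitle

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $m\ge2$, and let $\{\phi_j\}$ be a real orthonormal basis of $L^2(M)$ with $\Delta\phi_j=\lambda_j^2\phi_j$. Fix $\eta_*>0$. A \emph{window} is an interval $I=[\lambda-\eta,\lambda]$ with $\eta_*\le\eta\le\lambda$, and its \emph{Riemannian random wave} is
$$f=\sum_{\lambda_j\in I}c_j\phi_j,\qquad c_j\ \text{independent standard Gaussians}.$$
We study the linear statistics of the zero set,
$$X_\psi=\int_{\{f=0\}}\psi\,dS,$$
where $dS$ is hypersurface measure, along sequences of windows with $\lambda\to\infty$.

Zelditch \cite{Z} considered the fixed frequency ensemble ($\eta=1$) and the cut-off ensemble ($\eta=\lambda$). His Theorem 1 gives the limit of $\lambda^{-1}\E X_\psi$ and, for analytic metrics, the bound $\Var X_\psi=O(\lambda^2)$. Here we determine the limiting distribution of $X_\psi$ and the size of its variance.

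\subsection{Statement of results on normal fluctuations}

Put
$$N=(2\pi)^{-m}\mathrm{vol}\{\xi\in\R^m:|\xi|\in I\}\asymp\eta\lambda^{m-1},\qquad
L=\begin{cases}\log(e\lambda/\eta),&m=2,\\ 1,&m\ge3.\end{cases}$$
Let $\Sigma(x)$ be the covariance matrix of $N^{-1/2}(f(x),\lambda^{-1}\nabla f(x))$. Its Euclidean counterpart is $\Sigma_0=\diag(1,\ell_0^2\,\mathrm{Id})$, where $m\ell_0^2$ is the mean of $|\xi|^2/\lambda^2$ over $\{|\xi|\in I\}$. Fix an open set $U\subset M$, possibly $M$ itself, and set
$$\epsilon=\sup_{x\in U}|\Sigma(x)-\Sigma_0|.$$
A sequence of windows is \emph{admissible on $U$} if for some $c_0>0$
\begin{equation}\label{ND}\Sigma(x)\ge c_0\,\mathrm{Id}\qquad(x\in U),\end{equation}
and if, when $m=2$, also $\epsilon\le\epsilon_0$. The constant $\epsilon_0>0$ depends only on $(M,g)$ and $\eta_*$, and is fixed in \S\ref{SURF}. The following are admissible for large $\lambda$.
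\begin{itemize}
\item[(a)] On \emph{every} $(M,g)$, with $U=M$: all windows with $\eta\ge\eta_0(M,g)$. Indeed $\epsilon\le C/\eta$ by Theorem \ref{WEYL}.
\item[(b)] Windows of any fixed length, if at each point of $\overline U$ the directions of geodesic loops have measure zero. Then $\epsilon\to0$ by \cite[Theorem 2]{CH1}.
\item[(c)] Windows of length $2\pi/T$ centered at the eigenvalue clusters, if all geodesics are simple closed curves of length $T$. Then $U=M$ and $\epsilon\to0$ by \cite[Theorem 2]{CGK}.
\end{itemize}
We write $V_q$ for the variance of the projection of $X_\psi$ on the $q$th Wiener chaos (see \S\ref{CHAOS}).

\begin{maintheo}\label{CLT}
Suppose the windows are admissible on $U$, and let $\psi\in C_c^\infty(U)$ be nonnegative and not identically zero. Then:
\begin{enumerate}
\item For large $\lambda$,
$$c\lambda^{2-m}L\le\Var X_\psi-V_2\le C\lambda^{2-m}L,\qquad
V_2\le C\,\frac{\lambda^{3-m}}{\eta}\Big(\epsilon+\frac\eta\lambda\Big)^2.$$
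\item $(X_\psi-\E X_\psi)/\sqrt{\Var X_\psi}$ converges in law to a standard Gaussian.
\end{enumerate}
\end{maintheo}

In particular, on every manifold and for all $\eta_0\le\eta\le\lambda$, the total nodal volume $X_1$ is asymptotically normal, and
\begin{equation}\label{TWOSIDED}
c\lambda^{2-m}L\le\Var X_1\le C\big(\lambda^{2-m}L+\lambda^{3-m}\eta^{-3}\big).
\end{equation}
The sign condition on $\psi$ cannot be dropped, since $X_\psi=0$ for spherical harmonics when $\psi$ is odd.

\subsection{Statement of results on the variance}

\begin{maintheo}\label{UNIV}
Let $(M,g)$ be arbitrary and $0\not\equiv\psi\in C^\infty(M)$. Suppose that $\eta/\lambda\to\kappa\in[0,1]$ and $\eta^3L/\lambda\to\infty$. Then $X_\psi$ is asymptotically normal, and
$$\Var X_\psi\sim\sigma^2_{m,\kappa}\,\lambda^{2-m}L\int_M\psi^2,$$
where $\sigma_{m,\kappa}>0$ depends only on $m$ and $\kappa$. Moreover $\sigma^2_{2,0}=1/(256\pi)$.
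\end{maintheo}

One might hope for the same law in all admissible windows. This is false, and the condition $\eta^3L/\lambda\to\infty$ is exactly what is needed.

\begin{maintheo}\label{SHARP}
For each $m\ge2$ there are $(M,g)$ and $\eta_1,c>0$ with the following property. Given any sequence $\eta_1\le\eta_k\le k^{2/5}$, there are windows with $\lambda=k+O(1)$ and $\eta=\eta_k+o(1)$ for which, with $\psi=1$ and $k$ large,
$$\Var X_1\ge V_2\ge c\lambda^{3-m}\eta^{-3}.$$
If $\eta^3L/\lambda$ stays bounded, the asymptotic formula of Theorem \ref{UNIV} fails for these windows.
\end{maintheo}

Thus both bounds in (\ref{TWOSIDED}) are attained. We also obtain the almost sure convergence without averaging that was conjectured in \cite{Z}, in cases (b) and (c) among others. Put $\alpha_m=\Gamma(\frac{m+1}2)/(\sqrt\pi\,\Gamma(\frac m2))$.

\begin{maincor}\label{AS}
Suppose the $k$th window has $\lambda\ge ck$, and that $\epsilon\to0$. For $\psi\in C_c^\infty(U)$ and any coupling of the waves, $\lambda^{-1}X_\psi-\alpha_m\ell_0\int\psi\to0$ almost surely.
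\end{maincor}

\subsection{The main tools}

On a general manifold the spectral projection kernel has no usable pointwise decay away from the diagonal. We do not need any. The norms that enter the chaos expansion can only grow when the projection is replaced by a smooth majorant, and the majorant can be chosen to see only short times. This gives the upper bounds.

For the lower bound we must rule out cancellation between distant points at which $f$ is strongly correlated. We test a high chaos against vectors chosen, by a dimension count, so that such points all contribute with the same sign, up to a negligible error. On surfaces the extra logarithm comes from the fourth chaos and a Hardy-type inequality.

\subsection{Earlier work}

The closest results are those of Stecconi and Todino \cite{ST2}. They prove that $\Var X_1\asymp\lambda^{2-m}$ when $\kappa>0$, and give upper bounds in the other regimes. For $\eta=1$ and no conjugate points their bound is $O(\lambda^{3-m}/\log\lambda)$, improving on Canzani and Hanin \cite{CH2}. They ask for the order of the variance and for a central limit theorem. For those unit windows, Theorem \ref{CLT} and Keeler's estimate $\epsilon=O(1/\log\lambda)$ \cite{K} give $O(\lambda^{3-m}/\log^2\lambda)$ together with asymptotic normality. Gass \cite{G1} proved almost sure convergence for $\eta=\lambda^\tau$, $0<\tau\le1$.

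The constant $1/(256\pi)$ is Berry's \cite{B}. Variance asymptotics and central limit theorems were known for spherical harmonics on $S^2$ \cite{W,MRW}, for Euclidean waves \cite{NPR,G2}, and on shrinking balls in certain surfaces \cite{DNPR}. Windows of length $o(\lambda)$ on $S^2$ are studied in \cite{T}. For spherical harmonics on $S^m$, $m\ge3$, Marinucci, Rossi and Todino \cite{MRT} proved $\Var X_1=O(\lambda^{2-m})$ and conjectured that this is sharp. There $\epsilon=O(1/\lambda)$, so Theorem \ref{CLT} proves their conjecture and adds the central limit theorem. Some lower bound on the size of the ensemble is necessary, because single eigenspaces of the torus have non-Gaussian fluctuations \cite{MPRW}.

We use the chaos expansion of \cite{ST1} and the approach to limit theorems of \cite{KL,NP}. The reduction to $\int f^4$ in \S\ref{SURF} extends an idea of \cite{MRW}. Lemma \ref{DOM}(1) is a form of the classical majorant principle for even exponents.

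Two questions are left open. We do not find the order of $V_2$ for short windows on a given manifold, say of negative curvature; this involves the true size of the Weyl remainder. On surfaces, we do not treat windows shorter than $\eta_0$ which satisfy (\ref{ND}) but have $\epsilon>\epsilon_0$.

\section{Background on chaos expansions and spectral kernels}

\subsection{Assumptions and notation}

After multiplying $g$ by a constant we may assume $\eta\ge1$. We always assume (\ref{ND}), $\psi\in C^\infty_c(U)$ and $\lambda$ large. Unless stated otherwise, constants may depend on $(M,g)$, $c_0$, $U$ and $\psi$, but not on the window.

Write $d=d(x,y)$ for the distance. Let $\Pi$ be the projection onto $\hcal_I=\mathrm{span}\{\phi_j:\lambda_j\in I\}$, and let $r(x,y)=N^{-1}\Pi(x,y)$. Put
$$p_x(h)=(h(x),\lambda^{-1}\nabla h(x))\in E_x:=\R\oplus T_xM,$$
$$\jcal_x=N^{-1/2}p_x:\hcal_I\to E_x,\qquad\Sigma(x,y)=\jcal_x\jcal_y^*.$$
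Thus $\Sigma(x)=\Sigma(x,x)$. The norm $|\Sigma(x,y)|$ is the Hilbert--Schmidt norm. Theorem \ref{WEYL} gives
\begin{equation}\label{BERN}
\dim\hcal_I\le CN,\qquad|\nabla^ih(x)|\le C_iN^{1/2}\lambda^i\|h\|\quad(h\in\hcal_I).
\end{equation}
Hence $|\Sigma(x,y)|$ is bounded and $C\lambda$-Lipschitz.

\subsection{\label{CHAOS}The chaos expansion}

For a symmetric tensor $T\in\hcal_I^{\otimes q}$ let $\ical_q(T)$ be the multiple Wiener integral. It is linear in $T$, and $\ical_q(e^{\otimes q})=H_q(\langle f,e\rangle)$ for unit vectors $e$, where $H_q$ is the Hermite polynomial. One has $\E\,\ical_q(T)^2=q!\|T\|^2$.

Let $x\in U$ and let $u\in T_xM$ be a unit vector. Applying Gram--Schmidt to the functionals $h\mapsto h(x)$ and $h\mapsto dh_x(u)$ gives orthonormal vectors $\gamma_x,\gamma_{x,u}\in\hcal_I$. For $h\in\hcal_I$ put
$$a=\langle h,\gamma_x\rangle,\qquad b=\langle h,\gamma_{x,u}\rangle,\qquad
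\ell=\frac{(\Sigma_{00}\Sigma_{uu}-\Sigma_{0u}^2)^{1/2}}{\Sigma_{00}}.$$
Then $a$ and $b$ are linear in $\jcal_xh$, with coefficients that are smooth functions of $\Sigma(x)$, and $c\le\ell\le C$. The following is \cite[Theorem 1.1]{ST1} in our notation.

\begin{prop}
In $L^2$, $X_\psi=\sum_{q\ \mathrm{even}}X_\psi[q]$ with $X_\psi[q]=\ical_q(T_q)$, where
\begin{equation}\label{TQ}
\langle T_{2k},h^{\otimes2k}\rangle=\frac{(-1)^k\alpha_m\lambda}{2^kk!}\int_M\psi(x)\fint_{S_xM}\ell\,W_k(a,b)\,du\,dx,
\end{equation}
$$W_k(a,b)=\sum_{j=0}^k\binom kj\frac{a^{2k-2j}b^{2j}}{1-2j}.$$
\end{prop}

We may therefore write $X_\psi[q]=\lambda\int\psi F_q(x)\,dx$, with $F_q(x)$ in the $q$th chaos of $\jcal_xf$. Since $\binom{2n}n\le4^n$, we have $\E F_q(x)^2\le C\sum_j(2j-1)^{-2}$, uniformly in $q$. The orthogonal projections onto the ranges of $\jcal_x^*$ and $\jcal_y^*$ have a product of norm at most $|\Sigma(x,y)|/c_0$. Hence, with $C$ independent of $q$,
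\begin{equation}\label{COV}
|\E F_q(x)F_q(y)|\le C\big(|\Sigma(x,y)|/c_0\big)^q.
\end{equation}

\subsection{Smooth majorants}

Let $\rho$, $K_\nu$ and $t_1<t_0\le1$ be as in Theorem \ref{PARA}. Fix an even Schwartz function $\theta$ with $\supp\hat\theta\subset[-t_1,t_1]$ such that
$$\theta\ge1\ \text{on }[-1,1],\qquad\theta(\tau)\ge\int_{|\tau|}^\infty|\rho|.$$
A rapidly convergent sum of translates of one nonnegative band-limited function has these properties. For $0\le\mu\le\lambda$ and $1\le s\le\lambda$ put
$$\theta_{\mu,s}(\tau)=\theta\Big(\frac{\tau-\mu}s\Big)+\theta\Big(\frac{\tau+\mu}s\Big),\quad\text{so that}\quad
\theta_{\mu,s}(\sqrt\Delta)=\int_\R\theta\Big(\frac{\nu-\mu}s\Big)K_\nu\,d\nu.$$
By finite propagation speed the kernel of this operator is supported in $d\le t_0/s$. So Theorem \ref{PARA}(1) gives
\begin{equation}\label{THETA}
|\nabla_x^i\nabla_y^j\theta_{\mu,s}(\sqrt\Delta)(x,y)|\le Cs\lambda^{m-1+i+j}G_s(x,y),
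\end{equation}
where $G_s=(1+\lambda d)^{-\frac{m-1}2}\mathbf 1_{d\le t_0/s}$. Write $G=G_\eta$ and $R=\lambda/\eta$. In polar coordinates one finds
\begin{equation}\label{GINT}
\lambda^m\int G^n\,dy\le CR,\quad CR^{1/2},\quad CL,\quad C\qquad\text{for }n=2,3,4,6\text{ respectively.}
\end{equation}

For a rapidly decreasing function $\beta$ put
$$\Sigma_\beta(x,y)=N^{-1}\sum_j\beta(\lambda_j)\,p_x(\phi_j)\otimes p_y(\phi_j).$$
Let $\tilde\Sigma=\Sigma_{\theta_{\lambda,\eta}}$. Then $|\tilde\Sigma|\le CG$.

\begin{lem}\label{DOM}
\begin{enumerate}
\item If $|\beta|\le\beta'$ on $[0,\infty)$ and $q$ is even, then $\iint|\Sigma_\beta|^q\le\iint|\Sigma_{\beta'}|^q$. In particular
\begin{equation}\label{L46}
\iint|\Sigma|^4\le C\lambda^{-m}L,\qquad\iint|\Sigma|^6\le C\lambda^{-m}.
\end{equation}
\item Let $T=\int(\jcal_x^*)^{\otimes q}w(x)\,dx$, with $w(x)\in E_x^{\otimes q}$ symmetric. Then
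$$\|T\|^2\le\iint\langle w(x),\tilde\Sigma(x,y)^{\otimes q}w(y)\rangle\,dx\,dy.$$
For $0<s<q$, the contraction of $T$ with itself in $s$ indices satisfies
$$\|T\otimes_sT\|^2\le C_q\sup|w|^4\;\|G^s\|_{HS}^2\|G^{q-s}\|_{op}^2.$$
Here $G^n$ denotes the operator with kernel $G(x,y)^n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expanding the power gives
$$N^q\iint|\Sigma_\beta|^q=\sum_{j_1,\dots,j_q}\beta(\lambda_{j_1})\cdots\beta(\lambda_{j_q})\Big(\int\prod_{i=1}^{q/2}\langle p_x(\phi_{j_{2i-1}}),p_x(\phi_{j_{2i}})\rangle\,dx\Big)^2.$$
This proves the inequality. For (\ref{L46}) use $\mathbf 1_I\le\theta_{\lambda,\eta}$ and (\ref{GINT}).

(2) Let $\tilde\jcal_x=N^{-1/2}p_x\circ\theta_{\lambda,\eta}^{1/2}(\sqrt\Delta)$, acting on $L^2(M)$. Then $\tilde\jcal_x\tilde\jcal_y^*=\tilde\Sigma(x,y)$. Also $\jcal_x^*=D\tilde\jcal_x^*$, where $D=(\mathbf 1_I\theta_{\lambda,\eta}^{-1/2})(\sqrt\Delta)$ has norm at most one. Thus $T=D^{\otimes q}\tilde T$, where $\tilde T$ is defined using $\tilde\jcal_x$. The first claim is $\|T\|\le\|\tilde T\|$.

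Regard $T$ as an operator from $(q-s)$-tensors to $s$-tensors. Then $\|T\otimes_sT\|^2$ is the fourth power of its Schatten $4$-norm, which is at most that of $\tilde T$. Expanding the latter as an integral over $M^4$ bounds it by $C_q\sup|w|^4\tr(G^sG^{q-s}G^sG^{q-s})$. The trace is at most $\|G^sG^{q-s}\|_{HS}^2$.
\end{proof}

\section{Upper bounds and asymptotic normality}

In this section $\psi$ may change sign.

\subsection{The second chaos}

Regard $T_2$ as a symmetric operator on $\hcal_I$. By (\ref{TQ}),
\begin{equation}\label{T2}
\langle T_2h,h\rangle=\frac{\alpha_m\lambda}2\int\psi\fint\ell\,(b^2-a^2)\,du\,dx.
\end{equation}
Let $T_2^0$ be obtained by replacing $\Sigma(x)$ with $\Sigma_0$ in the coefficients.

\begin{lem}\label{SECOND}
We have $\|T_2-T_2^0\|_{op}\le C\epsilon\lambda/N$ and $\|T_2^0\|_{op}\le C\eta/N$. Consequently $\|T_2\|_{op}\le C\lambda/N$ and $V_2\le C\lambda^2N^{-1}(\epsilon+\eta/\lambda)^2$.
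\end{lem}

\begin{proof}
The first bound follows from $\int|\jcal_xh|^2dx\le2\|h\|^2/N$. Next,
$$\langle T_2^0h,h\rangle=\frac{\alpha_m\ell_0\lambda}{2N}\int\psi\Big(\frac{|\nabla h|^2}{m\ell_0^2\lambda^2}-h^2\Big).$$
Here $|\nabla h|^2=h\Delta h-\frac12\Delta(h^2)$, $\|(\lambda^{-2}\Delta-1)h\|\le2\eta\|h\|/\lambda$ and $m\ell_0^2=1+O(\eta/\lambda)$. Moving $\Delta$ from $h^2$ onto $\psi$ gives the second bound. Finally $V_2\le2\dim\hcal_I\,\|T_2\|_{op}^2$.
\end{proof}

\subsection{The higher chaoses}

\begin{prop}\label{TAIL}
We have $V_4\le C\lambda^{2-m}L$, $\sum_{q\ge6}V_q\le C\lambda^{2-m}$, and
$$\lim_{Q\to\infty}\limsup_{\lambda\to\infty}\lambda^{m-2}\sum_{q>Q}V_q=0.$$
\end{prop}

\begin{proof}
The bound on $V_4$ follows from (\ref{COV}) and (\ref{L46}). For the rest, use a partition of unity to write $\psi=\sum\psi_i$, with $\sum|\psi_i|=|\psi|$ and $|\nabla\psi_i|\le C\lambda$. The $\psi_i$ are supported in balls $B_i$ of radius $1/\lambda$ whose doubles have bounded overlap. Put $Y_i=\lambda^{m-1}X_{\psi_i}$.

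\emph{Step 1: $\E Y_i^4\le C$.} In normal coordinates dilated by $\lambda$, the field $\tilde f=N^{-1/2}f$ has variance at least $c_0$ on a cube containing $B_i$. By (\ref{BERN}) and the Sobolev inequality, $\E\|\tilde f\|_{C^n}^2\le C_n$ there.

We count zeros on a segment as in \cite[Chapter 3]{AW}. If there are at least $12k$ of them, one of $k$ equal subsegments contains $12$. By Rolle's theorem, $|\tilde f|\le Ck^{-12}\|\tilde f\|_{C^{12}}$ at its left endpoint. Hence the probability of $12k$ zeros is at most
$$\mathbf P(\|\tilde f\|_{C^{12}}>k^6)+k\cdot Ck^{-6}\le Ck^{-5}.$$
So the number of zeros has a bounded fourth moment. The area of a hypersurface is at most the sum, over the coordinate directions, of its integrated intersection numbers with lines in that direction. This proves Step 1.

\emph{Step 2: $\omega(Q):=\limsup_\lambda\sup_i\sum_{q>Q}\E Y_i[q]^2$ tends to $0$.} Otherwise there are sequences $\lambda\to\infty$, $Q\to\infty$ and $i$ along which the sum stays above a positive constant. Let $t=1-1/Q$ and $f_t=tf+\sqrt{1-t^2}f'$, with $f'$ an independent copy of $f$. Mehler's formula gives
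$$\E\big(Y_i(f)-Y_i(f_t)\big)^2=2\sum_q(1-t^q)\E Y_i[q]^2\ge\sum_{q>Q}\E Y_i[q]^2.$$
Along a subsequence, in the dilated coordinates, the metrics converge to the flat one and $\psi_i$ converges uniformly. Also $(\tilde f,\tilde f_t)$ converges in law in $C^2$ to a pair $(f_\infty,f_\infty)$. The Gaussian field $f_\infty$ has nondegenerate $1$-jets, so $0$ is almost surely a regular value, by Bulinskaya's lemma \cite[Chapter 6]{AW}. At such a function the weighted nodal area is continuous in the function, the metric and the weight. Thus $Y_i(f)-Y_i(f_t)\to0$ in probability, and in $L^2$ by Step 1. This is a contradiction.

\emph{Step 3.} Call a pair $(i,j)$ \emph{close} if $|\Sigma|>c_0/2$ somewhere on $B_i\times B_j$. Since $|\Sigma|$ is $C\lambda$-Lipschitz, the number of close pairs is at most $C\lambda^{2m}\iint|\Sigma|^6\le C\lambda^m$. By Cauchy--Schwarz they contribute at most $C(\omega(Q)+o(1))\lambda^{2-m}$ to $\sum_{q>Q}V_q$. For $Q\ge5$, (\ref{COV}) shows that the other pairs contribute at most $C2^{-Q}\lambda^2\iint|\Sigma|^6\le C2^{-Q}\lambda^{2-m}$.
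\end{proof}

\subsection{Asymptotic normality}

\begin{prop}\label{NORMAL}
If $\Var X_\psi\ge c\lambda^{2-m}L$, then $X_\psi$ is asymptotically normal.
\end{prop}

\begin{proof}
Put $\sigma^2=\Var X_\psi$ and $\delta=\lambda^{2-m}/(\eta^2L)$. Then $\delta\to0$; for $m=2$ this is because $\eta^2L\ge\log\lambda$. By Lemma \ref{SECOND},
$$\|T_2\otimes_1T_2\|^2\le\|T_2\|_{op}^2\,\sigma^2\le C\delta\sigma^4.$$
Let $q\ge4$ and, by symmetry, $s\le q/2$. We use Lemma \ref{DOM}(2) with $|w|\le C_q\lambda$, together with (\ref{GINT}), Schur's test and $G\le1$. If $s=1$, then $\|G^s\|_{HS}^2\|G^{q-s}\|_{op}^2\le C\lambda^{-3m}R^2$. If $s\ge2$, the same product is at most $C\lambda^{-3m}LR^2$. In both cases
$$\|T_q\otimes_sT_q\|^2\le C_q\lambda^{4-3m}LR^2\le C_q\delta\sigma^4.$$
Every subsequence has a further subsequence along which all the ratios $V_q/\sigma^2$ converge. By Proposition \ref{TAIL} their limits sum to one, and Theorem \ref{FOURTH} applies.
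\end{proof}

\begin{proof}[Proof of Corollary \ref{AS}]
By (\ref{TQ}), $\lambda^{-1}\E X_\psi=\alpha_m\ell_0\int\psi+O(\epsilon)$. Hypercontractivity gives $\E(\lambda^{-1}X_\psi[2])^4\le C\lambda^{-4}V_2^2\le C\lambda^{2-2m}$. Also $\lambda^{-2}\sum_{q\ge4}V_q\le C\lambda^{-m}L$. Both bounds are summable in $k$, so the Borel--Cantelli lemma applies.
\end{proof}

\section{Lower bounds: Proof of Theorem \ref{CLT}}

\subsection{A lower bound in all dimensions}

\begin{prop}\label{LOWER}
If $0\le\psi\not\equiv0$, then $\sum_{q\ge6}V_q\ge c\lambda^{2-m}$.
\end{prop}

Fix a closed ball on a neighborhood of which $\psi\ge c$. By (\ref{L46}) and Chebyshev's inequality, it contains a closed set $A$, of at least half its volume, such that
\begin{equation}\label{GOOD}
\int|\Sigma(x,y)|^6dy\le C\lambda^{-m}\qquad(x\in A).
\end{equation}
Let $\hcal_x\subset\hcal_I$ be the range of $\jcal_x^*$, a space of dimension $m+1$. By (\ref{ND}), a unit vector $e\in\hcal_x$ satisfies $|\jcal_ye|\le C|\Sigma(x,y)|$ for all $y$.

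\begin{lem}\label{GAP}
There is $\delta>0$ such that, for large $\lambda$ and every $x\in A$, some unit vector $e_x\in\hcal_x$ satisfies $|\langle e_x,\gamma_y\rangle|\le1-\delta$ for all $y\in\supp\psi$.
\end{lem}

\begin{proof}
Suppose not. Choose an orthonormal basis $e_0,\dots,e_m$ of $\hcal_x$ and put $P(y)=N^{-1/2}(e_0(y),\dots,e_m(y))$. The projection of $\gamma_y$ to $\hcal_x\simeq\R^{m+1}$ is $P(y)/\sqrt{r(y,y)}$, and it has norm at most one. Our assumption gives a sequence of windows and of points $x\in A$ such that, for every $e\in S^m$,
\begin{equation}\label{COVER}
\sup_{y\in\supp\psi}|e\cdot P(y)|/\sqrt{r(y,y)}\to1.
\end{equation}

The map $P$ is $C\lambda$-Lipschitz, and $\int|P|^6\le C\lambda^{-m}$ by (\ref{GOOD}). Therefore the set $\{y\in\supp\psi:|P(y)|^2\ge c_0/4\}$ is covered by a bounded number of balls $B(y_i,1/\lambda)$ with $y_i\in\supp\psi$. Pass to a subsequence along which this number is constant and, in dilated normal coordinates at each $y_i$,
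$$P\to P_i(z),\qquad r\to r_i(z,z')\qquad\text{in }C^\infty_{loc}.$$

The operator $\lambda^{-2}\Delta$ is a contraction on $\hcal_I$. So (\ref{BERN}) gives $|\Delta^nP_i|\le C$ and $|(\Delta_z+\Delta_{z'})^nr_i|\le C2^n$, with $C$ independent of $n$. Hence $P_i$ and $r_i$ have compactly supported Fourier transforms, and they are real analytic.

Now $r_i(z,z)\ge c_0$ on $\R^m$, whereas $P_i\in L^6(\R^m)$ by Fatou's lemma. So the analytic function $r_i(z,z)-|P_i(z)|^2$ is not identically zero, and its zero set $Z_i$ has measure zero. The smooth maps $\pm P_i(z)/\sqrt{r_i(z,z)}$ send $Z_i$ to null subsets of the $m$-dimensional sphere $S^m$. Choose $e\in S^m$ outside these finitely many sets. Taking a limit point in (\ref{COVER}) gives $i$ and $z$ with $P_i(z)/\sqrt{r_i(z,z)}=\pm e$. Then $z\in Z_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LOWER}]
The condition on $(x,e_x)$ is closed, so $e_x$ can be chosen measurable in $x$. We evaluate (\ref{TQ}) at $h=e_x$, calling the variable of integration $y$. All terms of $W_k$ except the first are nonpositive, and
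$$W_k(a,b)\le2a^{2k}-\frac1{2k}(a^2+b^2)^k.$$
Lemma \ref{GAP} and (\ref{GOOD}) give
$$\int\psi\fint\ell\,a^{2k}\,du\,dy\le C(1-\delta)^{2k-6}\lambda^{-m}.$$

Every vector of $\hcal_x$ lies in the plane spanned by $\gamma_x$ and $\gamma_{x,u}$ for some $u$. So $a^2+b^2=1$ at some point $(x,u)$. The function $a^2+b^2$ is $C\lambda$-Lipschitz in $y$ and $C$-Lipschitz in $u$. It thus exceeds $1-1/(2k)$ on a set of measure at least $c\lambda^{-m}k^{1-2m}$, on which $\psi\ge c$. Since $\psi\ge0$ everywhere,
$$\int\psi\fint\ell\,W_k\,du\,dy\le\big(C(1-\delta)^{2k}-ck^{-2m}\big)\lambda^{-m}.$$
Fix $k\ge3$ so large that the bracket is negative. Then $Y=\int_Ae_x^{\otimes2k}dx$ satisfies $|\langle T_{2k},Y\rangle|\ge c\lambda^{1-m}$. On the other hand,
$$\|Y\|^2=\iint_{A\times A}\langle e_x,e_y\rangle^{2k}\le C\iint|\Sigma|^6\le C\lambda^{-m}.$$
Hence $V_{2k}\ge\|T_{2k}\|^2\ge c\lambda^{2-m}$.
\end{proof}

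\subsection{\label{SURF}The logarithm on surfaces}

Let $m=2$ and $\epsilon\le1/8$, so that (\ref{ND}) holds with $c_0=1/8$. In this subsection, constants depend on $\psi$ only where indicated. Define $\ycal\in\hcal_I^{\otimes4}$ by $\langle\ycal,h^{\otimes4}\rangle=N^{-2}\int\psi h^4$. Then
$$\|\ycal\|^2=\iint\psi(x)\psi(y)r(x,y)^4\,dx\,dy.$$

\begin{lem}\label{TRI}
For $\psi$ of any sign, $\big\|T_4+\frac{\lambda}{96\sqrt2}\ycal\big\|^2\le C\epsilon^2L\|\psi\|_{L^2}^2+C_\psi$.
\end{lem}

\begin{proof}
Replace $\Sigma(x)$ by $\diag(1,\frac12\mathrm{Id})$ in the coefficients of (\ref{TQ}). By Lemma \ref{DOM}(2) and Schur's test, this changes $T_4$ by a tensor of squared norm at most $C(\epsilon+\eta/\lambda)^2L\|\psi\|_{L^2}^2$. Note that $(\eta/\lambda)^2L$ is bounded. With $\jcal_xh=(a,v)$, the right side of (\ref{TQ}) becomes
$$\frac{\lambda}{16\sqrt2}\int\psi\Big(P(a,v)-\frac{a^4}6\Big),\qquad
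P(a,v)=\frac76a^4-2a^2|v|^2-\frac12|v|^4.$$
We also write $P$ for the associated symmetric $4$-linear form. By Lemma \ref{DOM}(2) it suffices to show that
\begin{equation}\label{NULL}
\iint\psi(x)\psi(y)\langle P,\tilde\Sigma(x,y)^{\otimes4}P\rangle\,dx\,dy=O_\psi(\lambda^{-2}).
\end{equation}

The region $d\le1/\lambda$ is harmless. For $1/\lambda\le d\le t_0/\eta$, integrating Theorem \ref{PARA}(2) in $\nu$ gives
$$N^{-1}\theta_{\lambda,\eta}(\sqrt\Delta)(x,y)=\mathrm{Re}\,Z,\qquad Z=\mathsf a\,e^{i\lambda d},\qquad|\nabla^j\mathsf a|\le Cd^{-j}(\lambda d)^{-1/2}.$$
Here derivatives of $e^{i(\nu-\lambda)d}$ are acceptable because $\eta\le1/d$. Consequently
$$\tilde\Sigma(x,y)=\mathrm{Re}\,(Z\,\mathbf e_x\otimes\mathbf e_y)+O((\lambda d)^{-3/2}),\qquad\mathbf e_x=(1,i\nabla_xd),\quad\mathbf e_y=(1,i\nabla_yd).$$
The error contributes $O(\iint(1+\lambda d)^{-3})=O(\lambda^{-2})$ to (\ref{NULL}).

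The main term is a linear combination of $Z^j\bar Z^{4-j}$, $0\le j\le4$. Its coefficients are constant, because $P$ is rotation invariant. The coefficient of $|Z|^4$ contains the factor $P(\mathbf e_x,\mathbf e_x,\bar{\mathbf e}_x,\bar{\mathbf e}_x)$. This is a multiple of the mean over $t$ of $P(\mathrm{Re}(e^{it}\mathbf e_x))$, which equals
$$\frac76\cdot\frac38-2\cdot\frac18-\frac12\cdot\frac38=0.$$
The other terms have phases $e^{i(2j-4)\lambda d}$ with $j\ne2$. In polar coordinates about $x$ their amplitudes are $O(\lambda^{-2}d^{-1})$, with radial derivatives $O(\lambda^{-2}d^{-2})$. One integration by parts gives $O(\lambda^{-2})$.
\end{proof}

\begin{lem}\label{HARDY}
For $x\in U$ and $\eta\le s_0\le\lambda$,
$$\int_{d\le1/s_0}r(x,y)^4dy\ge c\lambda^{-2}\log(\lambda/s_0).$$
\end{lem}

\begin{proof}
Let $s_0\le s\le\lambda$. Since $\theta_{\lambda,s}\ge1$ on $I$, (\ref{THETA}) gives
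$$c\le r(x,x)\le\int r(x,y)\,\theta_{\lambda,s}(\sqrt\Delta)(x,y)\,dy\le Cs\lambda^{1/2}\int_{d\le1/s}|r|\,d^{-1/2}\,dy.$$
Write $d^{-1/2}=d^{1/4}d^{-3/4}$ and apply H\"older's inequality. This yields
$$c\le s\lambda^2\int_{d\le1/s}d(x,y)\,r(x,y)^4\,dy.$$
Now integrate against $ds/s$ over $[s_0,\lambda]$.
\end{proof}

\subsection{Proof of Theorem \ref{CLT}}

The upper bounds are Lemma \ref{SECOND} and Proposition \ref{TAIL}. The lower bound is Proposition \ref{LOWER}, unless $m=2$ and $L$ is large.

In that case, choose $t>0$ so that $\{\psi\ge t\}$ carries half of $\int\psi^2$. Choose $\delta_\psi>0$ so that $\psi(y)\ge\psi(x)/2$ whenever $\psi(x)\ge t$ and $d\le\delta_\psi$. Lemma \ref{HARDY} with $s_0=\max(\eta,1/\delta_\psi)$ gives
$$\lambda^2\|\ycal\|^2\ge c(L-C_\psi)\|\psi\|_{L^2}^2,$$
with $c$ independent of $\psi$. We now fix $\epsilon_0\le1/8$ small in terms of this $c$ and the constant $C$ of Lemma \ref{TRI}. Then $V_4\ge c_\psi L$ as soon as $L$ exceeds a constant depending on $\psi$. This proves (1), and (2) follows from Proposition \ref{NORMAL}. \qed

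\section{The universal variance: Proof of Theorem \ref{UNIV}}

Take $U=M$. We assume at first only that $\eta\to\infty$ and $\eta/\lambda\to\kappa$, and prove the following.

\begin{prop}\label{ASYM}
The quantity $\Var X_\psi$ if $\kappa>0$, or $\Var X_\psi-V_2$ if $\kappa=0$, is asymptotic to $\sigma^2_{m,\kappa}\lambda^{2-m}L\int\psi^2$, with $\sigma_{m,\kappa}$ as in Theorem \ref{UNIV}.
\end{prop}

\begin{proof}
Fix $0<\delta<1$. Put $s=\delta\eta$ and $\chi=\mathbf 1_I*s^{-1}\rho(\cdot/s)$, and let $\beta(\tau)=\chi(\tau)+\chi(-\tau)$. For large $s$ we have $\beta(\sqrt\Delta)=\int\chi(\nu)K_\nu\,d\nu$. The choice of $\theta$ gives
$$|\mathbf 1_I-\beta|\le\theta_{\lambda,s}+\theta_{\lambda-\eta,s}\quad\text{on }[0,\infty).$$
Write $\Sigma=\Sigma'+\Sigma''$ with $\Sigma'=\Sigma_\beta$, and correspondingly $r=r'+r''$. Arguing as for (\ref{THETA}), and using Lemma \ref{DOM}(1), we get for even $q$
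\begin{equation}\label{SPLIT}
|\Sigma'|\le CG_{\delta\eta},\qquad\iint|\Sigma''|^q\le C_q\delta^q\iint G_{\delta\eta}^q,
\end{equation}
with constants independent of $\delta$.

\emph{Case 1: $\kappa>0$ or $m\ge3$.} Let $q\ge2$ be even, with $q\ge4$ if $\kappa=0$. Then $\lambda^m\iint|\Sigma''|^q\le C\delta$. Since $\delta$ is arbitrary, (\ref{SPLIT}) implies
$$\lim_{t\to\infty}\limsup_{\lambda\to\infty}\lambda^m\iint_{\lambda d>t}|\Sigma|^q=0.$$
By Theorem \ref{WEYL}, $\Sigma(x,\exp_x(z/\lambda))$ converges, uniformly for $x\in M$ and bounded $z$. Its limit is the $1$-jet covariance of the stationary field on $\R^m$ with uniform spectral measure on $\{1-\kappa\le|\xi|\le1\}$ (the unit sphere if $\kappa=0$).

The covariance $\E F_q(x)F_q(y)$ is a universal continuous function of $\Sigma(x)$, $\Sigma(y)$ and $\Sigma(x,y)$, and it obeys (\ref{COV}). It follows that $\lambda^{m-2}V_q\to v_q\int\psi^2$, with $v_q$ depending only on $q,m,\kappa$. Proposition \ref{TAIL} allows us to sum over $q$. The sum is positive, by Proposition \ref{LOWER} with $\psi=1$. Since $L$ converges in this case, the claim follows.

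\emph{Case 2: $\kappa=0$ and $m=2$.} Now $L\to\infty$ and $\epsilon\to0$. By Proposition \ref{TAIL} and Lemma \ref{TRI},
$$\Var X_\psi-V_2=24\|T_4\|^2+O(1)=\frac{\lambda^2}{768}\|\ycal\|^2+o(L).$$
By (\ref{SPLIT}),
$$\lambda^2\iint(r'')^4\le C\delta^4\big(L+\log\tfrac1\delta\big),\qquad\lambda^2\iint_{d>t_0/\eta}(r')^4\le C\log\tfrac e\delta.$$
For $d\le t_0/\eta$ we use Theorem \ref{PARA}(3), the bound $|\partial_\nu(\nu J_0(\nu d))|\le C(1+|\nu|d)^{1/2}$, and $N=\frac{\eta\lambda}{2\pi}(1+O(\eta/\lambda))$. These give
$$r'(x,y)=J_0(\lambda d)+O\big(\eta\lambda^{-1}(1+\lambda d)^{1/2}\big).$$
The fourth power of this error has integral $O(\lambda^{-2})$ over $d\le t_0/\eta$. Letting $\delta\to0$ slowly, we conclude that $r$ differs from $J_0(\lambda d)\mathbf 1_{d\le t_0/\eta}$ by $o((\lambda^{-2}L)^{1/4})$ in $L^4(M\times M)$. Finally $\int_0^RJ_0(t)^4t\,dt=\frac3{2\pi^2}\log R+O(1)$. Hence $\lambda^2\|\ycal\|^2\sim\frac3\pi L\int\psi^2$, and $\sigma_{2,0}^2=1/(256\pi)$.
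\end{proof}

The hypothesis $\eta^3L/\lambda\to\infty$ forces $\eta\to\infty$. If $\kappa=0$, Lemma \ref{SECOND} and $\epsilon\le C/\eta$ give
$$V_2\le C\lambda^{2-m}(\lambda\eta^{-3}+\eta/\lambda)=o(\lambda^{2-m}L).$$
Theorem \ref{UNIV} now follows from Propositions \ref{ASYM} and \ref{NORMAL}. \qed

\section{Optimality of the threshold: Proof of Theorem \ref{SHARP}}

Let $M$ be a connected manifold containing disjoint isometric copies of the band $\{|x_{m+1}|<1/2\}$ in the unit sphere $S^m$ and of a Euclidean ball of radius $R_0+2$. The large constant $R_0$ is chosen below. Put
$$\nu_k=\sqrt{k(k+m-1)},\qquad\Lambda_k=(\nu_k-1/k,\nu_k+1/k].$$
The band creates a cluster of eigenvalues in $\Lambda_k$, which has little mass in the flat ball. We show that this forces $\Sigma$ to be anisotropic, and that the second chaos detects the anisotropy.

\subsection{An anisotropic cluster}

\begin{lem}\label{CLUSTER}
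If $R_0$ is large, there is a smooth traceless symmetric $2$-tensor $\Theta$ on $M$ such that, for large $k$,
$$\Big|\sum_{\lambda_j\in\Lambda_k}\int\Theta(\nabla\phi_j,\nabla\phi_j)\Big|\ge ck^{m+1}.$$
\end{lem}

\begin{proof}
Consider the spherical harmonics of degree $k$ whose angular momentum $n$ under $SO(m)$ is at least $0.99k$. They span a space of dimension at least $2c_1k^{m-1}$, with $c_1=c_1(m)>0$. For large $k$, the potential $n(n+m-2)/(1-x_{m+1}^2)$ exceeds $1.01\nu_k^2$ on $|x_{m+1}|\ge1/5$. By Agmon's estimate these harmonics are exponentially small on $|x_{m+1}|\ge1/4$, together with their derivatives.

Cut off an orthonormal basis of this space to $\Omega=\{|x_{m+1}|<1/3\}$. We obtain functions $u_i$ on $M$, orthonormal up to $O(k^{-\infty})$, with $\|(\Delta-\nu_k^2)u_i\|=O(k^{-\infty})$. Let $\Pi_k$ be the spectral projection for $\Lambda_k$. Then $\|u_i-\Pi_ku_i\|=O(k^{-\infty})$, and so
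$$\int_\Omega\Pi_k(x,x)\,dx=\|\Pi_k\mathbf 1_\Omega\|_{HS}^2\ge c_1k^{m-1}.$$

Next let $\vartheta\ge0$ be an even Schwartz function with $\vartheta\ge1$ on $[-1,1]$ and $\supp\hat\vartheta\subset[-1,1]$. For $k\ge R_0$,
$$\Pi_k\le\sum_\pm\vartheta\big(R_0(\sqrt\Delta\pm\nu_k)\big).$$
On the unit ball $\Omega'$ at the center of the flat region, the kernel of the right side is the Euclidean one, by finite propagation speed. Hence $\Pi_k(x,x)\le C(m)k^{m-1}/R_0$ on $\Omega'$ for large $k$.

Choose smooth functions $\zeta_1\ge\mathbf 1_\Omega$ supported in the band and $\zeta_2\ge0$ supported in $\Omega'$, with equal integrals, independently of $R_0$. For large $R_0$ the function $\zeta=\zeta_1-\zeta_2$ satisfies
$$\int\zeta(x)\Pi_k(x,x)\,dx\ge\tfrac12c_1k^{m-1}.$$
Since $\int\zeta=0$, there is a smooth vector field $Y$ with $\mathrm{div}\,Y=\zeta$. Let $\Theta$ be the traceless symmetric part of $\nabla Y$. The Rellich identity gives
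$$\int\nabla Y(\nabla\phi_j,\nabla\phi_j)=\frac12\int\zeta\,(|\nabla\phi_j|^2-\lambda_j^2\phi_j^2)=-\frac14\int\phi_j^2\,\Delta\zeta=O(1).$$
Therefore $\int\Theta(\nabla\phi_j,\nabla\phi_j)=-\frac{\lambda_j^2}m\int\zeta\phi_j^2+O(1)$. Sum over the $O(k^{m-1})$ frequencies in $\Lambda_k$.
\end{proof}

\subsection{Proof of Theorem \ref{SHARP}}

Put $B=-\lambda^{-2}\mathrm{div}(\Theta\nabla\,\cdot\,)$. The two windows $[\nu_k-\eta_k,\nu_k\pm1/k]$ differ by $\Lambda_k$. By Lemma \ref{CLUSTER}, one of them satisfies
\begin{equation}\label{TRACE}N^{-1}|\tr\Pi B|\ge c/\eta.\end{equation}
We take this window as $I$, and test $T_2$ against $\Pi B\Pi$, whose Hilbert--Schmidt norm is $O(N^{1/2})$.

First we compute
$$\Xi(x):=\jcal_x\Pi B\Pi\jcal_x^*=N^{-1}\sum_{\lambda_j\in I}p_x(\Pi B\phi_j)\otimes p_x(\phi_j).$$
Let $\tau_j$ be the distance from $\lambda_j\in I$ to the endpoints of $I$. For $\lambda_l\notin I$ we have
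$$(\lambda_l^2-\lambda_j^2)\langle B\phi_j,\phi_l\rangle=\langle[\Delta,B]\phi_j,\phi_l\rangle,\qquad|\lambda_l^2-\lambda_j^2|\ge\tfrac12\tau_j(\lambda+\lambda_l).$$
Since $\|[\Delta,B]\phi_j\|\le C\lambda$, it follows that
$$\int|p_x((1-\Pi)B\phi_j)|^2dx\le C\min(1,\tau_j^{-2}).$$
Each unit interval contains $O(\lambda^{m-1})$ of the $\lambda_j$, so the sum over $j$ is $O(\lambda^{m-1})$. By Cauchy--Schwarz, replacing $\Pi B\phi_j$ with $B\phi_j$ changes $\Xi$ by $O(\eta^{-1/2})$ in $L^1(M)$. Theorem \ref{WEYL} evaluates the resulting sum. Since $\Theta$ is traceless and $\eta\le C\lambda^{2/5}$, we obtain, in $L^1(M)$,
$$\Xi=\fint_{S_xM}\Theta(\omega,\omega)\diag(1,\omega\otimes\omega)\,d\omega+O(\eta^{-1/2})=\mu_m\diag(0,\Theta)+O(\eta^{-1/2}),$$
where $\mu_m=2/(m(m+2))$.

Write (\ref{T2}) as $\lambda\int\langle w(\Sigma(x)),\jcal_xh\otimes\jcal_xh\rangle\,dx$. We have $\Sigma(x)-\Sigma_0=O(1/\eta)$, and $\fint\Theta(u,u)\,du=0$. Hence
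\begin{align*}
\langle w(\Sigma)-w(\Sigma_0),\diag(0,\Theta)\rangle
&=\frac{\alpha_m}2\fint\frac{\Theta(u,u)\,du}{(\Sigma_{00}\Sigma_{uu}-\Sigma_{0u}^2)^{1/2}}\\
&=-\frac{\alpha_m}{4\ell_0^3}\fint\Theta(u,u)\Sigma_{uu}\,du+O(\eta^{-2}).
\end{align*}
The last average integrates over $M$ to $\mu_mN^{-1}\tr\Pi B$. By (\ref{TRACE}),
$$\big|\tr\big((T_2-T_2^0)\Pi B\Pi\big)\big|\ge\lambda\big(c\eta^{-1}-C\eta^{-3/2}\big).$$
By Lemma \ref{SECOND}, $|\tr(T_2^0\Pi B\Pi)|\le C\eta=o(\lambda/\eta)$. If $\eta_1$ is large, we conclude that
$$V_2=2\|T_2\|^2\ge\frac{c}{N}\Big(\frac\lambda\eta\Big)^2\ge c\lambda^{3-m}\eta^{-3}.$$

Suppose finally that $\eta^3L/\lambda$ is bounded, so that $V_2\ge c\lambda^{2-m}L$. Along a subsequence with $\eta\to\infty$, Proposition \ref{ASYM} shows that $\Var X_1$ exceeds the universal expression by a fixed factor greater than one. Along a subsequence with $\eta$ bounded, $V_2$ is of larger order than that expression. \qed

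\section{Appendix on spectral kernels and normal approximation}

We collect the standard results used above. Fix $t_0\in(0,1]$ sufficiently small compared with the injectivity radius. The first result is H\"ormander's Weyl law \cite{H}, with derivatives; see \cite[\S1]{CH1} for this form.

\begin{theo}\label{WEYL}
For $d(x,y)\le t_0$ and $\mu\ge0$,
$$\sum_{\lambda_j\le\mu}\phi_j(x)\phi_j(y)=(2\pi)^{-m}\int_{\xi\in T_y^*M,\ |\xi|\le\mu}e^{i\langle\exp_y^{-1}x,\xi\rangle}d\xi+\mathcal R_\mu(x,y),$$
where $|\nabla_x^i\nabla_y^j\mathcal R_\mu|\le C_{ij}(1+\mu)^{m-1+i+j}$.
\end{theo}

\begin{theo}\label{PARA}
Let $t_1=t_0/2$, and let $\hat\rho\in C_c^\infty(-t_0,t_0)$ be real, even and equal to $1$ on $[-t_1,t_1]$. Put $K_\nu=\rho(\sqrt\Delta-\nu)+\rho(\sqrt\Delta+\nu)$ for $\nu\in\R$. Its kernel is supported in $d\le t_0$, and:
\begin{enumerate}
\item $|\nabla_x^i\nabla_y^jK_\nu|\le C_{ij}(1+|\nu|)^{m-1+i+j}(1+|\nu|d)^{-(m-1)/2}$.
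\item For $0<d\le t_0$, $K_\nu=\mathrm{Re}(\mathsf a_\nu e^{i\nu d})$, where
$$|\nabla_{x,y}^j\mathsf a_\nu|\le C_j(1+|\nu|)^{m-1}d^{-j}(1+|\nu|d)^{-(m-1)/2}.$$
\item If $m=2$, then $K_\nu=\frac{|\nu|}{2\pi}J_0(\nu d)+O((1+|\nu|d)^{1/2})$ for $d\le t_0$.
\end{enumerate}
\end{theo}

These estimates come from inserting the Hadamard parametrix \cite[Chapters 2--3]{S} into $K_\nu=\frac1\pi\int\hat\rho(t)\cos(t\nu)\cos(t\sqrt\Delta)\,dt$. The leading term is the Euclidean kernel at distance $d$, multiplied by a smooth function $1+O(d^2)$. Each further term gains a factor $(1+|\nu|)^{-1}$. One then uses $\int_{S^{m-1}}e^{it\omega_1}d\omega=\mathrm{Re}(\mathsf a(t)e^{it})$ for $t\ge0$, with $\mathsf a$ a symbol of order $-(m-1)/2$.

The last result is a consequence of the fourth moment theorems of Nualart--Peccati and Peccati--Tudor; see \cite[Theorem 6.3.1]{NP}.

\begin{theo}\label{FOURTH}
Let $F_n=\sum_{q\ge1}\ical_q(T_{n,q})$. Suppose that $q!\|T_{n,q}\|^2\to v_q$ with $\sum v_q<\infty$, that $\|T_{n,q}\otimes_sT_{n,q}\|\to0$ for $0<s<q$, and that
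$$\lim_{Q\to\infty}\limsup_n\sum_{q>Q}q!\|T_{n,q}\|^2=0.$$
Then $F_n$ converges in law to a centered Gaussian of variance $\sum v_q$.
\end{theo}

\end{document}
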